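\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{\indent\bf Theorem}[section]
\newtheorem{lem}[thm]{\indent\bf Lemma}
\newtheorem{prop}[thm]{\indent\bf Proposition}
\theoremstyle{definition}
\newtheorem{rem}{\indent\it Remark}[section]
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\fm{\mathfrak{m}}
\def\ft{\mathfrak{t}}
\def\cd{\check{d}}
\def\wt{\mathrm{wt}\,}
\def\Sp{\mathrm{Sp}}
\begin{document}
\title[Higher Painlev\'e transcendents]{Higher Painlev\'e transcendents
attached to threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
To a rational quasi-homogeneous isolated hypersurface singularity of
dimension three, other than $A_1$, $A_2$, $A_3$ and $D_m$, we attach a system
of commuting non-autonomous algebraic Hamiltonian equations. Its order and its
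number of independent variables are read off from the weights. We prove that
the system has the Painlev\'e property and that each of its equations is
irreducible. The autonomous limit is a linear flow on intermediate Jacobians.
For example, cubic surfaces yield a system of order ten in four variables.
No isomonodromy linear system is used. Both properties follow from general
theorems on weighted homogeneous Lagrangian fibrations, and the same
construction produces the fifth Painlev\'e equation.
\end{abstract}
\maketitle
\allowdisplaybreaks

\section{Introduction}\label{sc1}
The Painlev\'e transcendents are now treated as nonlinear special functions.
Guzzetti \cite{Gu} tabulated the critical behaviours of the sixth ones.
Shimomura \cite{Sh} obtained convergent expansions at $x=0$, with their
monodromy data, for the fifth equation, whose $\sigma$-form \cite{JM} is
\begin{equation*}
\tag*{(V)}
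(xu'')^2=(u-xu'+2u'^2)^2-4(u'^4+e_2u'^2+e_3u'+e_4).
\end{equation*}
Two facts make such tables worth compiling. The solutions have no movable
singularities other than poles, and the general solution cannot be reduced to
classical functions (see \cite{Ni}, \cite{Um} for this notion).
Painlev\'e's problem is to find further equations with both properties.
In higher order the standard source of examples is the isomonodromy
deformation of linear systems, on which \cite{Sh} also rests.

The autonomous limit of an isomonodromy system is an algebraically integrable
system, linearised on Jacobians of spectral curves (cf. \cite{Na},
\cite{Chen}). Chiba \cite{Chi} and B{\l}aszak, Marciniak and Doma\'nski
\cite{BMD} reversed this limit for certain systems of Lax or St\"ackel type.
In order two, the work of Okamoto \cite{Ok}, Sakai \cite{Sak} and Saito, Takebe
and Terajima \cite{STT} recovers the equations from rational surfaces, with no
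linear system. Bonelli et al.\ \cite{BL} matched the Painlev\'e equations with
Seiberg--Witten geometries of rank one. A large supply of such geometries in
higher rank comes from rational threefold singularities \cite{SV}, \cite{XY},
and these are defined without any curve.

In this paper we show that these singularities define higher Painlev\'e
transcendents (Theorem \ref{thm2.1}). We complete the associated family of
intermediate Jacobians to a projective Lagrangian fibration and then apply two
general results. The first turns such a fibration into an algebraic
non-autonomous system, all of whose solutions continue along every path
(Theorem \ref{thm2.2}). The second deduces irreducibility from the monodromy
of the fibration and a single singular fibre (Theorem \ref{thm2.3}).

Several ideas are borrowed. The deformation along a line bundle is the twistor
deformation of Kaledin \cite{Ka}. It plays the part of Simpson's space of
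$\lambda$-connections \cite{Si}; Kontsevich and Soibelman \cite{KS} proposed
families of this kind for general integrable systems. Lemma \ref{lem3.1} is
Matsushita's argument \cite{Ma}. The symplectic form on intermediate Jacobians
is that of Donagi and Markman \cite{DM}, and its completion is modelled on
\cite{LSV} and \cite{Sac}. Proving irreducibility through Galois groups of
variational equations, by excluding an invariant affine structure, follows
\cite{Ca}, \cite{CW} and \cite{CL}.

Section \ref{sc2} states the results. Section \ref{sc3} constructs the system
formally. Theorems \ref{thm2.2}, \ref{thm2.3} and \ref{thm2.1} are proved in
Sections \ref{sc4}, \ref{sc5} and \ref{sc6}, and Section \ref{sc7} treats (V).
Our conventions are these:
\par
(1) varieties are complex and irreducible, and $U_{ij}:=U_i\cap U_j$;
\par
(2) weights for a $\C^*$-action are rescaled by a common positive rational
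factor, and $F$ has weight $w$ if $F(\rho\cdot y)=\rho^wF(y)$ for $\rho>0$;
\par
(3) a formal series has weight $w$ if each of its terms does;
\par
(4) a derivation is Hamiltonian if it equals $\{F,\cdot\}$ with $F$ regular.

\section{Main results}\label{sc2}
\subsection{Systems attached to singularities}\label{ssc2.1}
Let $M_1\to T$ be a dominant morphism of varieties of relative dimension $2n$,
and $V$ a vector field on $M_1$ lifting a vector field $\partial$ on $T$. This
is a differential system of order $2n$. A {\it generic solution} $y$ is a
differential embedding of $(\C(M_1),V)$ into an extension of
$(\C(T),\partial)$. We call $V$ {\it irreducible} if
\begin{equation}\label{2.1}
\mathrm{tr.deg}_K\,K(y)=0 \quad\text{or}\quad 2n
\end{equation}
for every generic solution $y$ and every differential subfield
$K\supset\C(T)$ of that extension.

\begin{rem}\label{rem2.1}
If $V$ is irreducible, $y$ is not algebraic over any tower of differential
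fields above $\C(T)$ in which each step either has transcendence degree less
than $2n$ or is strongly normal. Thus $y$ cannot be obtained from equations of
lower order, linear equations and abelian functions. Indeed, let $K\subset K_1$
be the step at which the number \eqref{2.1} drops. It has transcendence degree
at least $2n$, so it is strongly normal. Let $K_1'$ be a copy of $K_1$ free from
$K_1$ over $K$. The number \eqref{2.1} is $2n$ over $K_1'$ and $0$ over
$K_1K_1'$. But $K_1K_1'$ is generated over $K_1'$ by constants, and adjoining
them one at a time contradicts \eqref{2.1}.
\end{rem}

Let $f(z_1,\ldots,z_4)$ be a quasi-homogeneous polynomial with an isolated
critical point at the origin. By \cite{Sai} we may write
$$
f=g(z_1,\ldots,z_p)+z_{p+1}^2+\cdots+z_4^2,
$$
where $g$ has no terms of degree less than three. Let $q_i>0$ be the weight of
$z_i$ and $q_0$ that of $f$. The singularity is rational if and only if
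$q_1+\cdots+q_4>q_0$. We assume this and normalise $q_1+\cdots+q_4-q_0=1$.
Take a monomial basis $\varphi_1=1,\varphi_2,\ldots,\varphi_\mu$ of the Milnor
algebra containing $z_1,\ldots,z_p$, and set
$\Delta_\alpha:=q_0-\wt\varphi_\alpha$. The Hessian of $f$ has weight $2q_0-2$,
so these numbers are symmetric about $1$. Let $\Delta_1,\ldots,\Delta_n$ be
those greater than $1$, and $\Delta_{n+1},\ldots,\Delta_{n+l}$ those equal to
$0$. Let $k$ be the number of them in $(1,2)$. Then $l+k$ of them lie in
$(1,2]$. Put
\begin{equation}\label{2.2}
F=f+\sum_{b=1}^{l}s_b\varphi_{n+b}+\sum_{a=1}^{n}u_a\varphi_a,
\qquad Y=\{F=0\}\subset\C^4,
\end{equation}
and let $\overline{Y}$ be the closure of $Y$ in weighted projective space.

\begin{thm}\label{thm2.1}
Suppose that $f$ is not of type $A_1$, $A_2$, $A_3$ or $D_m$, and that
$l+k\ge 1$. Then there exist a non-empty Zariski open set $S\subset\C^l$ and a
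quasi-projective variety $M_1$ of relative dimension $2n$ over
$T=S\times\C^k$, with a generically non-degenerate Poisson bracket along the
fibres. The coordinate vector fields of $T$ lift to commuting algebraic vector
fields $V_1,\ldots,V_{l+k}$ on $M_1$, which preserve the bracket and have the
following properties.
\par
$(\mathrm{i})$ Every local solution extends to a holomorphic map from the
universal covering of $T$ to $M_1$.
\par
$(\mathrm{ii})$ Each $V_b$ is irreducible.
\par
$(\mathrm{iii})$ The autonomous limits of the $V_b$, in the sense of Theorem
$\ref{thm2.2}$, are independent Hamiltonian flows, linear on the intermediate
Jacobians of the threefolds $\overline{Y}$.
\end{thm}

By (i), rational functions on $M_1$ are meromorphic along the solutions on
which they are defined. This is the Painlev\'e property, and the fibres of
$M_1$ are the spaces of initial conditions.

\begin{rem}\label{rem2.2}
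For $f=z_1^3+z_2^3+z_3^3+z_4^3$ we have $n=5$, $l=4$, $k=0$. We obtain a system
of order ten whose independent variables are the four moduli of a cubic
surface. Its autonomous limit lives on intermediate Jacobians of cubic
threefolds, which are not Jacobians of curves \cite{CG}. For
$f=z_1^3+z_2^3+z_3^3+z_4^{3m}$ with $m\ge2$, the order is $24m-14$ and there
are seven independent variables.
\end{rem}

\begin{rem}\label{rem2.3}
The systems are constructed geometrically, and we do not give them in closed
form. We also do not decide whether they can be embedded in larger
isomonodromy systems.
\end{rem}

\subsection{Conical integrable systems}\label{ssc2.2}
Let $S=S_0\times S_+$. Here $S_0$ is an affine open subset of an affine space
with trivial $\C^*$-action, and $S_+$ is an affine space with coordinates of
positive weights. Let $ds$ be the standard volume form of $S$, and put
$R=\cO(S)$. Let $Z=\C^n\times S$, where the coordinates $u_a$ of $\C^n$ have
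weights $\Delta_a>1$. A {\it conical integrable system} is a projective
surjective equivariant morphism $\pi:X\to Z$ with the following data.
\par
(C.1) The variety $X$ has rational Gorenstein singularities. It carries an
$R$-linear Poisson bracket lowering weights by $1$, and $\{u_a,u_b\}=0$.
\par
(C.2) The general fibre $A$ of $\pi$ is an abelian variety of dimension $n$.
The bracket is generically given by a symplectic form $\omega$ along the fibres
of $X\to S$, and $\omega^n\wedge ds$ generates the canonical sheaf of $X$.
\par
(C.3) Commuting vector fields $\partial_1,\ldots,\partial_l$ are given on $S$,
and $\partial_b$ lowers weights by $w_b\ge0$. On the members $U_i$ of a finite
invariant affine covering of $X$, they lift to homogeneous vector fields
$v_{b,i}$ preserving the bracket. The commutators $[v_{b,i},v_{c,i}]$ are
Hamiltonian, and $v_{b,i}-v_{b,j}=\{h_{b,ij},\cdot\}$ for a cocycle $h_b$ of
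regular functions of weight $1-w_b$.

Fix $\lambda=\sum\theta_\nu L_\nu\in\mathrm{Pic}(X)\otimes\C$ with
$(\lambda|_A)^n\ne0$, for instance an ample class. After refining the covering,
the $L_\nu$ have homogeneous transition functions $g_{\nu,ij}$. We regard
$\ell_{ij}=\sum\theta_\nu\log g_{\nu,ij}$ as an element of
$\C\otimes_\Z\cO(U_{ij})^\times$, so that it is a cocycle, and we set
$\{\log g,\cdot\}=g^{-1}\{g,\cdot\}$. Then
$$
\delta:\cO(Z)\to H^1(X,\cO),\qquad \delta G=[\{\ell_{ij},G\}]
$$
is an $R$-linear derivation lowering weights by $1$.

For each $a$ with $\Delta_a<2$ introduce a variable $t_a$ of weight
$2-\Delta_a$. Let $k$ be their number and put $T=S\times\C^k$. Denote the
fields $\partial/\partial t_a$ by $\partial_{l+1},\ldots,\partial_{l+k}$, and
the weights of the $t_a$ by $w_{l+1},\ldots,w_{l+k}$. Let $\hbar$ be a variable
of weight $1$.

\begin{thm}\label{thm2.2}
There exist a quasi-projective variety $M$ with a $\C^*$-action and an
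equivariant morphism $M\to T\times\C_\hbar$, flat over $(t,\hbar)$, such that
$\{t=\hbar=0\}=X$. The bracket of $X$ extends to a Poisson bracket along the
fibres of this morphism. There are vector fields $V_1,\ldots,V_{l+k}$ on $M$
with the following properties.
\par
$(\mathrm{i})$ The $V_b$ commute and preserve the bracket, and $V_b$ lifts
$\hbar\partial_b$.
\par
$(\mathrm{ii})$ The autonomous limit $V_b|_X$ is $\{H_b,\cdot\}$. Here $H_b=u_a$
if $\partial_b=\partial/\partial t_a$, and for $b\le l$ the function
$H_b\in\sum Ru_a$ is determined by $\delta H_b=[h_b]$.
\par
$(\mathrm{iii})$ Let $\tau:[0,1]\to T$ satisfy
$\tau'(\sigma)=\sum c_b(\sigma)\partial_b$ with continuous $c_b$. For every
initial point of $M_1=\{\hbar=1\}$ above $\tau(0)$, the equation
$y'=\sum c_b(\sigma)V_b(y)$ has a solution on the whole of $[0,1]$.
\end{thm}

\begin{rem}\label{rem2.4}
The $\partial_b$ may vanish somewhere. Equation (V) arises with
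$\partial_1=x\,\partial/\partial x$, and its critical point $x=0$ is the zero
locus of this field (Section \ref{sc7}).
\end{rem}

\subsection{Irreducibility}\label{ssc2.3}
Let $Z^\circ\subset Z$ be the open set over which $\pi$ is smooth. Consider the
following conditions.
\par
(I.1) For some $s\in S$, the monodromy group $\Gamma$ of $\pi$ over
$Z^\circ\cap(\C^n\times\{s\})$ is Zariski dense in the symplectic group $\Sp$ of
$H^1(A,\C)$.
\par
(I.2) There is a point $z^0\in Z$ whose fibre is reduced and irreducible, with
$X$ smooth and $\pi$ flat along it. Every neighbourhood of $z^0$ contains a loop
in $Z^\circ$, with $s$ constant, whose monodromy is non-trivial.

\begin{thm}\label{thm2.3}
Under $(\mathrm{I}.1)$ and $(\mathrm{I}.2)$, every $V_b$ with $H_b\neq0$ is
irreducible on $M_1$.
\end{thm}

\section{Formal deformation of an integrable system}\label{sc3}
\begin{lem}\label{lem3.1}
$H^*(X,\cO)$ is the exterior algebra over $\cO(Z)$ on
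$\delta u_1,\ldots,\delta u_n$. In particular, $H^j(X,\cO)$ has only positive
weights for $j\ge1$.
\end{lem}
\begin{proof}
We apply \cite[Theorem 2.1, Proposition 7.6]{Ko} to a resolution of $X$. Since
$X$ has rational singularities and trivial canonical sheaf, the modules
$H^j(X,\cO)$ are torsion-free, and integration over the fibres gives
$H^n(X,\cO)\simeq\cO(Z)$.

The restriction of $\delta u_a$ to $A$ is, up to a constant, the contraction of
$\lambda|_A\in H^1(A,\Omega^1)$ with $\{u_a,\cdot\}$. These $n$ vector fields
form a frame of $A$, on which the relative volume form takes a universal
constant value. Hence the integral of $\delta u_1\cup\cdots\cup\delta u_n$ is a
non-zero constant multiple of $(\lambda|_A)^n$. By cup product with the
complementary degree, the map $\bigwedge^j\cO(Z)^n\to H^j(X,\cO)$ is therefore
split injective. Its complement is torsion-free of rank zero, so it vanishes.
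\end{proof}

For a nilpotent Lie algebra of functions, $\exp$ denotes the
Campbell--Hausdorff group. It acts on functions through the bracket. Put
$\ft=(t_a)_a$.

\begin{lem}\label{lem3.2}
Let $\psi_{ij}\in\exp(\ft\,\cO(U_{ij})[t]/\ft^{\nu+1})$ be a cocycle, and
$X_\nu$ the deformation of $X$ obtained by gluing with it. Then $\psi$ extends
to a cocycle modulo $\ft^{\nu+2}$. Every global function on $X_{\nu-1}$ extends
to $X_\nu$, and the global functions on $X_\nu$ Poisson commute.
\end{lem}
\begin{proof}
The two obstructions have coefficients in $H^2(X,\cO)$ and $H^1(X,\cO)$. These
modules are free. It is therefore enough to prove all three assertions
analytically on $X_U=\pi^{-1}(U)$, for one polydisc $U\subset Z^\circ$.

The subsheaf $\mathcal{A}=\pi^{-1}\cO_U$ has zero bracket, and
$$
H^1(X_U,\mathcal{A})=\cO(U)\otimes H^1(A,\C)\longrightarrow H^1(X_U,\cO)
$$
is surjective. We claim that, on a finer covering, $\psi$ is cohomologous to
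$\exp\alpha$ for an additive cocycle $\alpha$ with values in
$\ft\mathcal{A}[t]$. If this holds modulo $\ft^j$, the discrepancy in degree $j$
is an additive cocycle of $\cO$. It is cohomologous to a cocycle of
$\mathcal{A}$, so the claim follows by induction.

Now $\exp\alpha$ is a cocycle to all orders, and it fixes $\mathcal{A}$. The
global functions of the corresponding deformation are
$\cO(U)[t]/\ft^{\nu+1}$. They extend and commute.
\end{proof}

Put $\fm=(\ft,\hbar)$. For an invariant affine open set $U$, let
$\mathfrak{g}(U)$ be the pronilpotent Lie algebra of sums $\hbar\ell+G$. Here
$\ell$ is a linear combination of logarithms of homogeneous units, and
$G\in\fm\,\cO(U)[[t,\hbar]]$ has weight $1$. The group $\exp\mathfrak{g}(U)$
acts on $\cO(U)[[t,\hbar]]$, preserving the bracket and the weights.

\begin{lem}\label{lem3.3}
There is a cocycle $\psi_{ij}\in\exp\mathfrak{g}(U_{ij})$ with
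$$
\log\psi_{ij}\equiv\hbar\ell_{ij}+\sum_a t_a\{\ell_{ij},u_a\}\pmod{\fm^2}.
$$
\end{lem}
\begin{proof}
The obstruction in degree $\nu\ge2$ has weight $1$. It is a sum of monomials of
degree $\nu$ in $(t,\hbar)$ with coefficients in $H^2(X,\cO)$. If a monomial
contains $\hbar$, its coefficient has negative weight and vanishes by Lemma
\ref{lem3.1}. The other coefficients vanish by Lemma \ref{lem3.2}.
\end{proof}

Let $\widehat{M}$ be the formal Poisson scheme glued by $\psi$. Its \v{C}ech
differential is $(\cd G)_{ij}=\psi_{ij}G_j-G_i$. By Lemma \ref{lem3.2}, each
$u_a$ extends to a $0$-cochain $\hat u_a$ of weight $\Delta_a$ which is
independent of $\hbar$ and is a cocycle modulo $\hbar$. Then
$\eta_a:=\cd\hat u_a/\hbar$ is a $1$-cocycle on $\widehat M$, and it reduces to
$\{\ell_{ij},u_a\}$ modulo $\fm$.

\begin{lem}\label{lem3.4}
$(1)$ Let $\kappa$ be a $1$-cocycle on $\widehat{M}$ of weight $w\le1$. Then
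$\hbar\kappa=\cd K$ for a cochain $K=\sum c_a\hat u_a+\hbar K'$ of weight $w+1$
with $c_a\in R[t,\hbar]$, and $[\kappa|_X]=\delta(K|_X)$.
\par
$(2)$ After extending coefficients from $R$ to $\C(S)$, the global functions on
$\widehat{M}$ are the elements of $\C(S)[[t,\hbar]]$.
\end{lem}
\begin{proof}
(1) Suppose $\kappa\equiv0$ modulo $\fm^\nu$. The coefficient of a monomial of
degree $\nu$ is a cocycle on $X$ of weight at most $1$. Its class is
$\sum c_a\delta u_a$, where $c_a\in\cO(Z)$ has weight less than $1$ and so lies
in $R$. Subtracting multiples of the $\eta_a$ and a coboundary, we achieve
$\kappa\equiv0$ modulo $\fm^{\nu+1}$. In the limit
$\kappa=\sum c_a\eta_a+\cd K'$. The $c_a$ are homogeneous, hence polynomial.

(2) Write a global function as $G(\hat u,t)+\hbar G'$, with
$G\in\C(S)[u][[t]]$ and a cochain $G'$. Then
$\sum G_{u_a}\eta_a+\cd G'\equiv0$ modulo $\hbar$. Suppose that the $G_{u_a}$ do
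not all vanish, and let $\nu$ be their least order in $t$. Modulo
$(\hbar,\ft^\nu)$ the cochain $G'$ is a cocycle, hence a polynomial in $\hat u$
and $t$. After subtracting this polynomial from $G'$, the terms of degree $\nu$
give a non-trivial linear relation among the $\delta u_a$. This contradicts
Lemma \ref{lem3.1}. Thus $G$ is independent of $u$. Subtract $G$, divide by
$\hbar$ and repeat.
\end{proof}

\begin{prop}\label{prop3.5}
On $\widehat{M}$ there are vector fields $V_b$, raising weights by $1-w_b$, with
the properties $(\mathrm{i})$ and $(\mathrm{ii})$ of Theorem $\ref{thm2.2}$.
They satisfy $V_b\hat u_a\equiv0$ modulo $\hbar$.
\end{prop}
\begin{proof}
For $b\le l$ put $v_i=v_{b,i}$ and $h=h_b$. For
$\partial_b=\partial/\partial t_a$ put $v_i=\partial/\partial t_a$ and $h=0$.
We work in the semidirect product of $\C v_i$ with the Lie algebra of functions
and logarithms, and identify $v_j$ with $v_i-h_{ij}$. Then
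$$
\kappa_{ij}:=\mathrm{Ad}(\psi_{ij})v_j-v_i
$$
contains no logarithms, and it is a $1$-cocycle on $\widehat{M}$ of weight
$1-w_b$. Modulo $\fm$ it equals $-h_{ij}$ in the first case and
$-\{\ell_{ij},u_a\}$ in the second. Lemma \ref{lem3.4} gives $K$ with
$\cd K=-\hbar\kappa$, which means
$\mathrm{Ad}(\psi_{ij})(\hbar v_j+K_j)=\hbar v_i+K_i$. Hence
\begin{equation}\label{3.1}
V_b:=\hbar v_i+\{K_i,\cdot\}
\end{equation}
is globally defined and has the stated restriction to $X$. The last assertion
follows from Lemma \ref{lem3.2}.

It remains to prove commutativity. By (C.3), $[V_b,V_c]=\{G_i,\cdot\}$ on each
chart. The series $(\cd G)_{ij}$ are Poisson central, so they lie in
$\C(S)[[t,\hbar]]$. All the charts meet, so adding such series to the $G_i$
makes $G$ a global function. By Lemma \ref{lem3.4} (2) it is central.
\end{proof}

\section{Proof of Theorem \ref{thm2.2}}\label{sc4}
\subsection{Algebraisation}\label{ssc4.1}
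Choose an ample equivariant line bundle $L$ on $X$ with $H^1(X,L^j)=0$ for
$j\ge1$, such that $\bigoplus_jH^0(X,L^j)$ is generated over $\cO(Z)$ by finitely
many homogeneous sections $e_i$ of $L$. Twisting by a character, we may suppose
that their weights lie in $[0,c]$ for an integer $c$. Consider the finite list
of sections $\xi=u^\alpha e_i$ with $|\alpha|\le c+1$. Call $\xi$ {\it low} if
$\wt\xi\le c$.

In the projective space with coordinates $\xi$, let $W$ be the open set where
some low coordinate is non-zero. If $\xi$ is low, each $u_a\xi$ is in the list.
Hence $X\to W\times S$ is a closed immersion. A monomial
$u^\alpha e_{i_1}\cdots e_{i_j}$ of weight at most $(c+1)j$ has
$|\alpha|\le(c+1)j$. So every section of $L^j$ of weight at most $(c+1)j$ is a
form of degree $j$ in the $\xi$, with coefficients in $R$.

The obstructions to extending $L$ equivariantly to $\widehat{M}$ lie in
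$H^2(X,\cO)$ and have negative weights. Thus $L$ extends to a line bundle
$\widehat{L}$. Homogeneous sections of $L^j$, $j\ge 1$, extend homogeneously; we
fix extensions of the $\xi$. Let $J$ be the kernel of
$$
Q:=R[t,\hbar][\xi]\longrightarrow\bigoplus_jH^0(\widehat{M},\widehat{L}^j).
$$
It is a prime ideal, homogeneous for the degree and for the weight. Let
$M\subset W\times T\times\C$ be the variety it defines.

Let $\beta$ be a homogeneous section of $\widehat{L}^j$ of weight at most
$(c+1)j$. Approximate it by elements of $Q$, degree by degree in $(t,\hbar)$.
The process stops, because $H^0(X,L^j)$ has no negative weights. So $\beta$
comes from $Q$, and it comes from $\fm Q$ if it vanishes on $X$. For an
arbitrary homogeneous $\beta$ and a low $\xi$, this applies to $\xi^i\beta$ when
$i$ is large. We draw two conclusions.

First, a homogeneous equation of $X$, multiplied by a power of a low $\xi$, lies
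in $J+\fm Q$. Thus $M\cap\{t=\hbar=0\}=X$ as schemes. Since $\widehat{M}$ is flat
over $\C[[t,\hbar]]$, it is the completion of $M$ along $X$. For every $y\in M$
the limit of $\rho\cdot y$ as $\rho\to0$ exists and lies in $X$. Hence flatness
along $X$ implies flatness everywhere.

Secondly, $\beta/\xi^j$ is regular on the chart $M_\xi=\{\xi\neq0\}$. The
expressions $\xi^2V_b(\xi'/\xi)$ and $\xi^4\{\xi'/\xi,\xi''/\xi\}$ are global
homogeneous sections on $\widehat{M}$. Therefore the $V_b$ and the bracket are
algebraic on $M$, which proves (i) and (ii).

For the same reason, a function on $M_\xi$ which is divisible by $\hbar$ on
$\widehat{M}$ is divisible by $\hbar$ on $M_\xi$. In particular
$N:=\{\hbar=0\}$ is reduced and irreducible. Then $\hbar$ has no root in
$\C(M)$, so $M_1$ is irreducible too.

The section $\hat u_a\xi$, defined modulo $\hbar$, extends homogeneously to
$\widehat{M}$. Dividing by $\xi$ gives a regular function $u_a^\xi$ of weight
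$\Delta_a$ on $M_\xi$, and
\begin{equation}\label{4.1}
u_a^\xi\equiv u_a^{\xi'},\qquad V_bu_a^\xi\equiv0\pmod{\hbar}.
\end{equation}
These functions define a morphism $\pi_N:N\to\C^n\times T$ extending $\pi$.

\subsection{Continuation of solutions}\label{ssc4.2}
We work above a compact subset of $S_0$. Let $m$ run over $\hbar$, the $t_a$ and
the coordinates of $S_+$. The function
$$
\Phi=\frac{\sum_{\xi\text{ not low}}|\xi|^2}{\sum_{\xi\text{ low}}|\xi|^2}
+\sum_m|m|^2
$$
is smooth and proper. Where $\Phi>0$, the derivative of
$\log\Phi(\rho\cdot y)$ with respect to $\log\rho$ is bounded below by a
positive constant. So each such point of $M$ is uniquely $\rho\cdot y_0$, with
$y_0$ in the compact set $\Sigma=M\cap\{\Phi=1\}$.

Take a smooth partition of unity $\chi_\xi$ on $\{\Phi=1\}$ subordinate to the
charts, and extend it invariantly under $\rho>0$. Choose $r>0$ such that all
$r/\Delta_a$ and $r/\wt m$ are integers. Put
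$$
E=\sum_{\xi\text{ low}}\chi_\xi E_\xi,\qquad
E_\xi=\sum_a|u_a^\xi|^{2r/\Delta_a}+\sum_m|m|^{2r/\wt m}.
$$
This function has weight $2r$. A zero of $E$ on $\Sigma$ would lie in the fibre
of $\pi$ over a fixed point of $Z$. Such a fibre is compact and invariant, so
$\Phi$ vanishes on it. Hence $E>0$ on $\Sigma$, and $E(\rho\cdot y_0)$ is
comparable to $\rho^{2r}$. In particular $\pi_N$ is proper.

Near a point of $\Sigma\cap M_{\xi'}$ we have
$$
V_bE=\sum_\xi\chi_\xi\,V_bE_\xi+\sum_\xi(V_b\chi_\xi)(E_\xi-E_{\xi'}).
$$
By \eqref{4.1} and $V_bm=\hbar\partial_bm$, this gives $|V_bE|\le C|\hbar|$ on
$\Sigma$. If $y=\rho\cdot y_0\in M_1$ with $\rho\ge1$, then
$\hbar(y_0)=1/\rho$, and
$$
|V_bE(y)|=\rho^{2r+1-w_b}|V_bE(y_0)|\le C\rho^{2r-w_b}\le C'E(y).
$$
By Gronwall's inequality, a solution of $y'=\sum c_bV_b(y)$ stays in a compact
subset of $M_1$ for $0\le\sigma\le1$. Local existence and uniqueness hold at
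singular points too, since $V_b$ extends locally to an ambient vector field
preserving the ideal of $M_1$. This proves (iii). \hfill$\square$

\section{Proof of Theorem \ref{thm2.3}}\label{sc5}
\subsection{Formal first integrals}\label{ssc5.1}
Write $V=V_b$, and denote points of $\C^n\times T$ by $(u,\tau)$. Let $G$ be a
holomorphic function of $(u,\tau)$, with local lifts $G_i$ to $M$. The cocycle
$(G_j-G_i)/\hbar$ on $N$ defines a class which we again call $\delta G$, and
$\delta G=\sum G_{u_a}\delta u_a$.

Let $\mathcal{U}\subset\C^n\times T$ be the Zariski open set over which $\pi_N$
is smooth and the $\delta u_a$ form a basis of $H^1(\cO)$ of the fibre. It
contains $Z^\circ$, and its fibres are abelian varieties. By (I.1) the very
general fibre is simple. The field $V$ is tangent to it, and is non-zero there
since $H_b\ne0$. We call such a fibre {\it good}. A good fibre contains no
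non-empty $V$-invariant divisor, because the stabiliser of such a divisor would
be the whole fibre.

Let $U=U_1\times U_2\subset\mathcal{U}$ be a polydisc, with $U_2\subset T$, and
put $N_U=\pi_N^{-1}(U)$. Let $\widehat{\cO}$ be the $\hbar$-adic completion of
the sheaf of holomorphic functions of $M$ along $N_U$. Let $\mathcal{K}$ be the
field of functions on $N_U$ given locally by formal Laurent series in $\hbar$
with meromorphic coefficients. It contains $\C(M)$. Let
$\mathcal{C}\subset\mathcal{K}$ consist of the series whose coefficients depend
on $\tau$ only.

\begin{lem}\label{lem5.1}
If $I\in\mathcal{K}$ and $VI=0$, then $I\in\mathcal{C}$.
\end{lem}
\begin{proof}
We may assume that $I$ has order zero in $\hbar$. Its leading term is constant
on good fibres, so it is a meromorphic function $G(u,\tau)$. Away from the poles
of $G$, write locally $I=G_i+\hbar I_i+O(\hbar^2)$. The differences $I_i-I_j$
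are holomorphic on $N$, and so are the functions $VI_i=-VG_i/\hbar$. Hence the
poles of the $I_i$ form a $V$-invariant divisor, which misses the very general
fibre. On that fibre $\delta G$ is a coboundary. Therefore $G$ depends on $\tau$
only.

We may now take $G_i=G$. Then $I_i$ is a global function on the very general
fibre, so it is constant there. The relation $\partial_bG+VI_i=0$ gives $VG=0$.
Repeat the argument with $I-G$.
\end{proof}

In the rest of this section, $d$ denotes the differential along the fibres of
$M\to T\times\C$. We use local coordinates $(u,\phi,\tau,\hbar)$ on $M$.

\begin{lem}\label{lem5.2}
For $c\in H^1(A,\C)$ there is a multivalued section $Y_c$ of $\widehat{\cO}$
with additive periods $\hbar c$. It is unique up to $\cO(U_2)[[\hbar]]$, and
$VY_c$ and $\{Y_c,Y_{c'}\}$ lie in this ring. When $c$ runs over a basis,
\begin{equation}\label{5.1}
(dY_c/\hbar)_c=P\cdot{}^t(du/\hbar,\,d\phi),
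\qquad P\in GL_{2n}(\widehat{\cO}).
\end{equation}
\end{lem}
\begin{proof}
The leading term $G$ of a global section of $\widehat{\cO}$ satisfies
$\delta G=0$. By induction, $H^0(\widehat{\cO})=\cO(U_2)[[\hbar]]$. This gives the
uniqueness, and also the assertion on the single-valued functions $VY_c$ and
$\{Y_c,Y_{c'}\}$.

For the existence we show that $\hbar\kappa$ is a coboundary for every
$1$-cocycle $\kappa$ of $\widehat{\cO}$ on a fixed Stein covering. The class of
$\kappa$ modulo $\hbar$ is $\sum\alpha_a\delta u_a$ with $\alpha_a\in\cO(U)$. The
connecting map of $0\to\cO\to\widehat{\cO}/\hbar^2\to\cO\to0$ is a derivation of
$H^*(N_U,\cO)$ extending $\delta$. It kills classes that lift, such as
$[\kappa]$ and $\delta u_a$. Thus $\sum\delta\alpha_a\cup\delta u_a=0$, which
says that $\sum\alpha_adu_a$ is closed. Write it as $dG$. Then
$\kappa_{ij}=(G_j-G_i)/\hbar+\hbar\kappa'_{ij}$ for suitable lifts $G_i$ and a
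new cocycle $\kappa'$. Iteration proves the claim.

Modulo $\hbar$, $Y_c$ is a function $G_c(u,\tau)$, and $\pm\delta G_c$ is the
image of $c$ in $H^1(\cO)$. Write $Y_c=G_c+\hbar Y'_c+\cdots$ locally. The rows
of $P$ modulo $\hbar$ are $(\partial_uG_c,\partial_\phi Y'_c)$. Suppose that the
row of some $c$ vanishes at a point of a fibre $A$. Then $\partial_uG_c=0$ on
$A$, so $c\in H^{1,0}(A)$. Moreover $Y'_c|_A$ is then independent of the local
coordinates and has periods $c$, so it is the abelian integral of $c$. Its
differential vanishes at a point, whence $c=0$.
\end{proof}

Thus the $Y_c$ are formal coordinates along the fibres, in which $V$ acts by
translations and the bracket has constant coefficients. By uniqueness the $dY_c$
continue over $\mathcal{U}$, and the monodromy acts on them through $c$. Choose
$U_2$ near the point $(s,0)$ of (I.1). Then $\Gamma$ is realised by loops on
which $\tau$ is constant. The form $\{Y_c,Y_{c'}\}$ is $\Gamma$-invariant, so
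its symplectic group is $\Sp$.

\subsection{Invariant tensors and connections}\label{ssc5.2}
\begin{lem}\label{lem5.3}
Let a line in a tensor construction on the vertical tangent bundle be defined
over $\C(M)$ and invariant under $V$. Then it is stable under the symplectic
group.
\end{lem}
\begin{proof}
In the frame $dY_c$, the ratios of its coordinates are killed by $V$. By Lemma
\ref{lem5.1} they are independent of $u$. The line is single-valued, so it is
stable under $\Gamma$, and hence under $\Sp$.
\end{proof}

\begin{lem}\label{lem5.4}
There is no $V$-invariant rational affine connection along the fibres of
$M\to T\times\C$.
\end{lem}
\begin{proof}
Let $\nabla$ be one. Its Christoffel symbols in the coordinates $Y_c$ lie in
$\mathcal{C}$, and form a $\Gamma$-invariant tensor of order three. Since
$-1\in\Sp$, they vanish. Thus $\nabla dY_c=0$ over the whole of $\mathcal{U}$.

Take the polar divisor of $\nabla$ on the smooth locus of $M\to T\times\C$,
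discard the component $N$, and let $\Pi$ be the closure of the rest. It is
$V$-invariant. Let $U'$ be a small polydisc in $\C^n\times T$ around the point
$z^0=(u^0,\tau^0)$ of (I.2). Over $U'$ the map $\pi_N$ is flat with reduced
irreducible fibres, and $M$ and $N$ are smooth. The divisor $\Pi|_N$ misses the
very general fibre. Hence over $U'$ it is the divisor of a holomorphic function
$G(u,\tau)$. Local equations of $\Pi$ lifting $G$ satisfy
$G_j=G_i(1+\hbar\eta_{ij})$, so
$$
\delta G=G\eta,\qquad \eta\in H^1(N_{U'},\cO).
$$

By Lemma \ref{lem3.1} and flatness, the sheaves $R^j\pi_*\cO$ commute with base
change at $z^0$. So the $\delta u_a$ span $H^1(\cO)$ of the fibre over $z^0$. By
the base change theorem and Nakayama's lemma, they generate $R^1\pi_{N*}\cO$
over $U'$, after shrinking $U'$. Write $\eta=\sum\alpha_a\delta u_a$ with
holomorphic $\alpha_a$. Then $G_{u_a}=\alpha_aG$, so $G$ is $G(u^0,\tau)$ times a
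unit. Consequently, for general $\tau$, the divisor $\Pi$ does not meet
$N_{U'}$.

Take coordinates $(u,\phi,\tau,\hbar)$ on a polydisc around a smooth point of the
fibre over $z^0$, and fix a general $\tau$. Near $\hbar=0$, the matrix of
$\nabla$ in the coframe $(du/\hbar,d\phi)$ can have poles only along $\hbar=0$.
Over $\mathcal{U}$ it equals $-P^{-1}dP$ by \eqref{5.1}, so it has no pole there
either. Put $P_0=P|_{\hbar=0}$. Then $P_0^{-1}dP_0$ is a flat connection form,
holomorphic on a whole polydisc in $(u,\phi)$. Hence $P_0$ is single-valued.
But $P_0$ is invertible, and continuation multiplies it by the monodromy on
$H^1(A,\C)$. This contradicts (I.2).
\end{proof}

\subsection{Completion of the proof}\label{ssc5.3}
Let $\mathcal{F}$ be the field $(\C(M),V)$ with its constants extended to their
algebraic closure. By Lemma \ref{lem5.1} these constants are algebraic over
$\C(T\times\C)$. Lemmas \ref{lem5.3} and \ref{lem5.4} remain true over
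$\mathcal{F}$: take the tensor product, respectively the mean, of the
conjugates.

Let $\Gamma_j$ be the group of $j$-jets of symplectic automorphisms of
$(\C^{2n},0)$. Its Lie algebra is
$\mathrm{Sym}^2\oplus\cdots\oplus\mathrm{Sym}^{j+1}$, with the truncated Poisson
bracket. The $j$-jets of Darboux coordinates along the fibres form a
$\Gamma_j$-torsor over $\mathcal{F}$, to which $V$ prolongs. Let
$G_j\subset\Gamma_j$ be its differential Galois group. The projections
$G_{j+1}\to G_j$ are surjective.

By Lemma \ref{lem5.3} and Chevalley's theorem, $G_1=\Sp$. As $\mathrm{Sym}^3$ is
an irreducible $\Sp$-module, either $G_2=\Gamma_2$ or $G_2$ is a Levi subgroup.
In the latter case $G_2$ is conjugate to the linear group $\Sp$, and this gives
an invariant connection. So $G_2=\Gamma_2$ by Lemma \ref{lem5.4}. Since
$\{\mathrm{Sym}^3,\mathrm{Sym}^i\}=\mathrm{Sym}^{i+1}$, we conclude that
$G_j=\Gamma_j$ for all $j$.

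Now let $K$ and $y$ violate \eqref{2.1}. The action identifies a finite covering
of $M\setminus N$ with $M_1\times\C^*$, and multiplies $V$ by a power of $\rho$.
After adjoining a transcendental constant, we may thus assume that $y$ is a
generic solution on $M$ and that $K\supset\C(T\times\C)$. We may also take $K$
algebraically closed. The Zariski closure $B$ of $y$ over $K$ is an invariant
subvariety of the fibre, with $0<\dim B<2n$.

The $j$-jet of $B$ at $y$ solves the prolonged system on the bundle of $j$-jets
of submanifolds. Its Zariski closure $B_j$ over $\mathcal{F}$ is therefore
invariant. Since $B$ is defined over a finitely generated field, $\dim B_j$ is
bounded independently of $j$. As $G_j=\Gamma_j$, the coordinate ring of our
torsor is a Picard--Vessiot ring. Invariant subvarieties of an associated bundle
then correspond to $\Gamma_j$-stable subvarieties of its fibre
\cite[Chapter 1]{PS}. So $\dim B_j$ is at least the dimension of a
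$\Gamma_j$-orbit.

Given a germ of a submanifold of dimension $\dim B$ at $0\in\C^{2n}$, choose a
linear function $\zeta$ which is non-zero on its tangent space and whose
Hamiltonian field is not tangent to it. The normal component of the Hamiltonian
field of $\zeta^{i+1}$ vanishes on the germ to order exactly $i$. Taking
$i=1,\ldots,j$, we see that every orbit has dimension at least $j$. This is a
contradiction for large $j$. \hfill$\square$

\section{Proof of Theorem \ref{thm2.1}}\label{sc6}
Let $S\subset\C^l$ be an affine open neighbourhood of $0$ on which
$f+\sum s_b\varphi_{n+b}$ has an isolated critical point, with Milnor basis
$\varphi_\alpha$. We shall shrink $S$ later to a non-empty affine open subset.
Put $Z=\C^n\times S$, and let $D\subset Z$ be the discriminant of \eqref{2.2}.

\subsection{The discriminant and the periods}\label{ssc6.1}
\begin{lem}\label{lem6.1}
The monomials $z_1,\ldots,z_p$ are among $\varphi_1,\ldots,\varphi_n$. For each
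$s$, the slice of $D$ is irreducible. At its general point, $Y$ has exactly one
singular point, which is a node.
\end{lem}
\begin{proof}
Let $q_1\ge\cdots\ge q_p$. We must show that $q_1+\sum_{i=1}^4q_i<2q_0$. On the
subspace $z_{j+1}=\cdots=z_p=0$, at least $j$ partial derivatives of $g$ are
non-zero, and each of these has weight at least $2q_j$. Hence
$q_0-q_{p+1-j}\ge2q_j$. It follows that $q_1<q_0/2$ and
$q_1+\cdots+q_p\le pq_0/3$, which suffices for $p\ge3$. For $p=2$ we have
$2q_1+q_2\le q_0$ and need strict inequality. In case of equality, either $g$ is
a cubic or its cubic part is a non-zero multiple of $z_1^2z_2$, so $f$ is of
type $D_m$. For $g=z_1^m$ the condition is $m>4$.

The equations $F=\partial_zF=0$ give $z_i=0$ for $i>p$, and can be solved for
the coefficients of $1,z_1,\ldots,z_p$. So they define an irreducible variety,
which is finite over the slice of $D$. By Sard's theorem, the critical points of
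$F$ are non-degenerate for general $u_2,\ldots,u_n$. A node $z$ gives a smooth
branch of the slice with conormal $\sum\varphi_a(z)du_a$, and this conormal
determines $z$. Hence there is only one node at a general point.
\end{proof}

Off $D$, the threefold $Y$ is diffeomorphic to the Milnor fibre. Let $\Lambda$
be $H_3(Y,\Z)$ modulo the radical of the intersection form, and put
$\omega_\alpha=\mathrm{Res}(\varphi_\alpha dz/F^2)$. By \cite{St},
$H^3(\overline{Y},\Q)=\mathrm{Hom}(\Lambda,\Q)$ is a polarised Hodge structure
with $h^{3,0}=0$, and $\omega_1,\ldots,\omega_n$ is a basis of $H^{2,1}$.

We use the following facts on vanishing cycles \cite[Part I]{AGV}. They generate
$H_3(Y,\Z)$. By Lemma \ref{lem6.1} they are conjugate up to sign under the
monodromy at fixed $s$. Since $f$ is adjacent to $A_2$, a vanishing cycle
$\gamma_0$ satisfies $\langle\Lambda,\gamma_0\rangle=\Z$. A group generated by
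the transvections of a single spanning orbit is Zariski dense in the symplectic
group \cite[4.4]{De2}. This will give (I.1).

The period $a_\gamma=\int_\gamma dz/dF$ has weight $1$, and
\begin{equation}\label{6.1}
\partial a_\gamma/\partial u_a=-\int_\gamma\omega_a,\qquad
\partial a_\gamma/\partial s_b=-\int_\gamma\omega_{n+b}.
\end{equation}
For $\gamma$ in the radical, $a_\gamma$ is independent of $u$ and hence zero. So
$a_\gamma$ is defined for $\gamma\in\Lambda$.

\begin{lem}\label{lem6.2}
The classes $\omega_1,\ldots,\omega_\mu$ form a basis of $H^3(Y,\C)$ off $D$.
At the general point of $D$ they form a frame of its canonical extension.
\end{lem}
\begin{proof}
Let $e$ be a local equation of $D$ at a general point. By the Picard--Lefschetz
formula for a node in four variables, the periods of $\varphi_\alpha dz/dF$ have
the form $\langle\gamma,\gamma_0\rangle eh\log e+h_\gamma$, with $h$ and
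$h_\gamma$ holomorphic. Differentiation in $u_1$ shows that $\omega_\alpha$ is a
section of the canonical extension.

The square of the determinant of the periods of the $\omega_\alpha$ is thus
holomorphic on $Z$. Its weight is $2\sum(1-\Delta_\alpha)=0$, so it is
independent of $u$. On the $u_1$-axis the forms $\varphi_\alpha dz/dF$ are a
basis of $H^3$ of the Milnor fibre, and their periods are positive powers of
$u_1$. Their derivatives $-\omega_\alpha$ are then a basis as well. Hence the
determinant vanishes nowhere.
\end{proof}

\subsection{The integrable system}\label{ssc6.2}
By \cite[4.4.3]{De1}, the intermediate Jacobians $(H^{2,1})^*/\Lambda$ form a
projective abelian scheme $X^\circ$ over $Z\setminus D$, with an algebraic
$\C^*$-action. By \eqref{6.1},
$$
X^\circ=\{(u,s,p_1,\ldots,p_n)\}\big/
(p\sim p+\partial_ua_\gamma,\ \gamma\in\Lambda).
$$
The relative form $\omega=\sum dp_a\wedge du_a$ descends to $X^\circ$. It has
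weight $1$ for the Euler field
$\mathcal{E}=\sum(\Delta_au_a\partial_{u_a}+(1-\Delta_a)p_a\partial_{p_a})$.

The form $\omega$ is algebraic. Indeed, both Gauss--Manin connections are
regular, so the $\omega_a$ are algebraic sections of the dual Lie algebra of
$X^\circ$. Consider the $2$-forms relative to $S$ which multiplication by $2$ on
$X^\circ$ multiplies by $2$. They form a coherent algebraic subsheaf of
$\Omega^1_{Z/S}\otimes(\mathrm{Lie}\,X^\circ)^*$, and $\omega$ corresponds to the
algebraic section $\pm\sum du_a\otimes\omega_a$.

The monodromy around $D$ is
$\gamma\mapsto\gamma\pm\langle\gamma,\gamma_0\rangle\gamma_0$, with
$\langle\Lambda,\gamma_0\rangle=\Z$. So at the generic point of $D$ the
reduction is semistable of toric rank one, and the N\'eron model $\mathcal{N}$
has connected fibre. Mumford's construction (\cite{Mu},
\cite[Theorem 3.5]{Ku}) gives a regular projective model. Its special fibre is a
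$\mathbb{P}^1$-bundle over an abelian variety with two sections glued, and its
smooth locus is $\mathcal{N}$. This model is the Proj of a section ring of
$\mathcal{N}$, so it descends from the completed strictly henselian base.

We thus extend $X^\circ$ to a smooth variety $X'$, projective over an open set
$Z'$ whose complement has codimension at least two. By Lemma \ref{lem6.2},
$\omega_1,\ldots,\omega_n$ is a frame of the canonical extension of $H^{2,1}$,
that is, of $(\mathrm{Lie}\,\mathcal{N})^*$. Hence $(u,s,p)$ are local
coordinates on $\mathcal{N}$. So $\omega$ is symplectic and $\mathcal{E}$ is
regular on $\mathcal{N}$.

\begin{prop}\label{prop6.3}
The morphism $X'\to Z'$ extends to $\pi:X\to Z$ satisfying $(\mathrm{C}.1)$,
$(\mathrm{C}.2)$, $(\mathrm{I}.1)$ and $(\mathrm{I}.2)$.
\end{prop}
\begin{proof}
Let $\Psi\ge0$ be the squared Hodge norm of $\sum\Delta_au_a\omega_a$. By
\eqref{6.1} it is a Hermitian form in the $a_\gamma$ with constant coefficients,
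and $(\Psi_{u_a\bar u_b})$ is the Gram matrix of the $\omega_a$. Thus $\Psi$ is
plurisubharmonic in $u$. It is bounded near the general point of each slice of
$D$, so it extends plurisubharmonically to each slice $\C^n$. As $D$ is finite
over $(u_2,\ldots,u_n,s)$, the maximum principle in $u_1$ shows that $\Psi$ is
locally bounded on $Z$.

The volume of a fibre in the coordinates $p$ is a constant times
$\det(\Psi_{u_a\bar u_b})$. By the Chern--Levine--Nirenberg inequality, this
determinant is locally integrable on $Z$. Therefore $\omega^n\wedge ds$ is
square integrable above compact subsets of $Z$. It is then regular on a smooth
compactification $\widetilde{X}$ of $X'$, projective over $Z$, whose boundary
$B$ is a simple normal crossing divisor.

Now $K_{\widetilde{X}}+B$ is equivalent to an effective divisor with support
$B$, and the image of $B$ has codimension at least two in $Z$. In this situation
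a minimal model program over $Z$ terminates and contracts $B$
\cite[Theorem 1.8]{Bi}. It changes nothing over $Z'$. Its outcome $X$ is klt,
and the complement of $\mathcal{N}$ in $X$ has codimension at least two. So
$\omega^n\wedge ds$ generates the canonical sheaf, and the singularities are
rational and Gorenstein.

The bracket and $\mathcal{E}$ extend to $X$ by normality. Since $\pi$ is proper,
$\mathcal{E}$ is complete, so the algebraic action on $X^\circ$ extends to $X$.
Condition (I.1) was shown above, and (I.2) holds at a general point of $D$.
\end{proof}

\subsection{The independent variables}\label{ssc6.3}
We verify (C.3) for $\partial_b=\partial/\partial s_b$. The relative $1$-form
$\vartheta=\iota_{\mathcal{E}}\omega$ on $\mathcal{N}$ satisfies
$d\vartheta=\omega$. Take an equivariant resolution $X^\sharp\to X$. Forms on the
smooth locus of a klt variety extend to any resolution
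\cite[Theorem 1.4]{GKKP}. We apply this to the general fibre of $X\to S$. After
shrinking $S$, the map $X^\sharp\to S$ is smooth and $\vartheta$ is regular on
$X^\sharp$.

The inverse image of an invariant affine open set $U_i$ has $H^1(\cO)=0$. So
there $\vartheta$ lifts to an absolute $1$-form $\vartheta_i$ of weight $1$. On
$\mathcal{N}\cap U_i$, let $v_{b,i}$ be the lift of $\partial_b$ which is
orthogonal to the fibres of $X\to S$ with respect to $d\vartheta_i$. Since
$d\vartheta_i$ is closed, $v_{b,i}$ preserves $\omega$, and $[v_{b,i},v_{c,i}]$
has the Hamiltonian $\pm d\vartheta_i(v_{b,i},v_{c,i})$. The coefficient of
$ds_b$ in $\vartheta_i-\vartheta_j$ is, up to sign, a Hamiltonian $h_{b,ij}$ of
$v_{b,i}-v_{b,j}$, and it is a cocycle. All these objects extend by normality.
This proves (C.3).

It remains to see that the $H_b$ are independent. In the coordinates above,
$$
\vartheta=\sum p_adu_a-d\Bigl(\sum\Delta_au_ap_a\Bigr).
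$$
Read as an absolute form, this expression changes by
$-\sum_b(\partial a_\gamma/\partial s_b)ds_b$ under
$p\mapsto p+\partial_ua_\gamma$. By \eqref{6.1}, the restriction of $[h_b]$ to a
smooth fibre $A$ is therefore $\pm\omega_{n+b}$ in
$H^3(\overline{Y},\C)/H^{2,1}=H^1(A,\cO)$. These $l$ classes are independent by
Lemma \ref{lem6.2}. Hence $H_1,\ldots,H_l$ are independent linear combinations
of the $u_a$ of weight $2$. The remaining $H_b$ are the $u_a$ of weight less
than $2$. Theorem \ref{thm2.1} now follows from Theorems \ref{thm2.2} and
\ref{thm2.3}, with $\lambda$ ample. \hfill$\square$

\section{The fifth Painlev\'e equation}\label{sc7}
Let $S=\C^4$ have coordinates $x,e_2,e_3,e_4$ of weights $1,2,3,4$. Let $n=1$
and $\wt u=2$, and put $P(a)=a^4+e_2a^2+e_3a+e_4$. Let
$X\subset\mathbb{P}^2\times Z$ be the family of plane cubics
\begin{equation}\label{7.1}
c^2=(u-xa+2a^2)^2-4P(a)=:-4xa^3+A_2a^2+A_1a+A_0.
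\end{equation}
Since $x,u,A_0,A_1,A_2$ are coordinates on $Z$, the variety $X$ is smooth. Put
$b=u-xa+2a^2$. The affine part $U_0$ is given by $b^2-c^2=4P(a)$, and we set
$$
\{b,a\}=c,\qquad\{c,a\}=b,\qquad\{b,c\}=-2P'(a).
$$
Then $\omega=\pm da\wedge du/c$, so (C.1) and (C.2) hold.

Lift $\partial_1=x\,\partial/\partial x$ to the field $v_0$ which kills $a$, $b$
and $c$. It preserves the bracket, and
$$
v_0u=xa=\tfrac14\bigl(A_2-(c/a)^2+A_1/a+A_0/a^2\bigr)
$$
is regular off the section $O$ at infinity. Near $O$ the function $\zeta=a/c$ is
a fibre coordinate, $1/a$ is regular, and
$\{\zeta^{-1},u\}=2xa+A_1/(2a)+A_0/a^2$. Hence
$v_1=v_0-\{(2\zeta)^{-1},\cdot\}$ is regular near $O$, and (C.3) holds with
$h_{01}=(2\zeta)^{-1}$.

Take $\ell_{01}=\log\zeta$. Then $\{\ell_{01},u\}-h_{01}$ is regular near $O$, so
$H_1=u$. We may choose $\psi_{01}=\exp(\hbar\ell_{01})$. In \eqref{3.1}, $K_0-u$
is $\hbar$ times a series of weight $1$ with coefficients regular on
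$X\setminus O$. The function $a$ has a pole on the line at infinity of the
fibres with $x=0$. So this series is a linear combination of $x$ and $\hbar$,
and it is central. Thus $V_1=\hbar v_0+\{u,\cdot\}$ over $U_0$.

If $L$ is a power of $\cO(1)$, we may take a low $\xi$ with
$\{\xi\ne0\}\cap X=U_0$. The ring $\cO(U_0)$ has no negative weights, so
$M_\xi=U_0\times\C$ by induction on the weight. For $\hbar=1$ we get
$x\,du/dx=xa$ and $x\,da/dx=c$. Substituting $a=u'$ and $c=xu''$ into
\eqref{7.1} gives (V).

\begin{thebibliography}{99}
\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko,
{\it Singularities of Differentiable Maps II}, Birkh\"auser, 1988.
\bibitem{Bi} C. Birkar, Existence of log canonical flips and a special LMMP,
Publ. Math. IH\'ES {\bf 115} (2012).
\bibitem{BMD} M. B{\l}aszak, K. Marciniak and Z. Doma\'nski, Systematic
construction of non-autonomous Hamiltonian equations of Painlev\'e-type I,
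arXiv:2001.02881.
\bibitem{BL} G. Bonelli, O. Lisovyy, K. Maruyoshi, A. Sciarappa and A. Tanzini,
On Painlev\'e/gauge theory correspondence, arXiv:1612.06235.
\bibitem{CL} S. Cantat and F. Loray, Holomorphic dynamics, Painlev\'e VI
equation and character varieties, arXiv:0711.1579.
\bibitem{Ca} G. Casale, Le groupo\"{\i}de de Galois de $P_1$ et son
irr\'eductibilit\'e, Comment. Math. Helv. {\bf 83} (2008).
\bibitem{CW} G. Casale and J.-A. Weil, Galoisian methods for testing
irreducibility of order two nonlinear differential equations, arXiv:1504.08134.
\bibitem{Chen} T. Chen, The associated map of the nonabelian Gauss--Manin
connection, Cent. Eur. J. Math. {\bf 10} (2012).
\bibitem{Chi} H. Chiba, Multi-Poisson approach to the Painlev\'e equations,
arXiv:1604.07847.
\bibitem{CG} C. H. Clemens and P. A. Griffiths, The intermediate Jacobian of the
cubic threefold, Ann. of Math. {\bf 95} (1972).
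\bibitem{De1} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES {\bf 40}
(1971).
\bibitem{De2} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES {\bf 52}
(1980).
\bibitem{DM} R. Donagi and E. Markman, Spectral covers, algebraically completely
integrable Hamiltonian systems, and moduli of bundles, Lecture Notes in Math.
{\bf 1620}, Springer, 1996.
\bibitem{GKKP} D. Greb, S. Kebekus, S. Kov\'acs and T. Peternell, Differential
forms on log canonical spaces, Publ. Math. IH\'ES {\bf 114} (2011).
\bibitem{Gu} D. Guzzetti, Tabulation of Painlev\'e 6 transcendents, Nonlinearity
{\bf 25} (2012).
\bibitem{JM} M. Jimbo and T. Miwa, Monodromy preserving deformation of linear
ordinary differential equations with rational coefficients II, Phys. D {\bf 2}
(1981).
\bibitem{Ka} D. Kaledin, On the coordinate ring of a projective Poisson scheme,
Math. Res. Lett. {\bf 13} (2006).
\bibitem{Ko} J. Koll\'ar, Higher direct images of dualizing sheaves I, Ann. of
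Math. {\bf 123} (1986).
\bibitem{KS} M. Kontsevich and Y. Soibelman, Wall-crossing structures in
Donaldson--Thomas invariants, integrable systems and mirror symmetry,
arXiv:1303.3253.
\bibitem{Ku} K. K\"unnemann, Projective regular models for abelian varieties,
semistable reduction, and the height pairing, Duke Math. J. {\bf 95} (1998).
\bibitem{LSV} R. Laza, G. Sacc\`a and C. Voisin, A hyper-K\"ahler
compactification of the intermediate Jacobian fibration associated with a cubic
4-fold, Acta Math. {\bf 218} (2017).
\bibitem{Ma} D. Matsushita, Higher direct images of dualizing sheaves of
Lagrangian fibrations, Amer. J. Math. {\bf 127} (2005).
\bibitem{Mu} D. Mumford, An analytic construction of degenerating abelian
varieties over complete rings, Compositio Math. {\bf 24} (1972).
\bibitem{Na} A. Nakamura, Autonomous limit of 4-dimensional Painlev\'e-type
equations and degeneration of curves of genus two, arXiv:1505.00885.
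\bibitem{Ni} K. Nishioka, A note on the transcendency of Painlev\'e's first
transcendent, Nagoya Math. J. {\bf 109} (1988).
\bibitem{Ok} K. Okamoto, Sur les feuilletages associ\'es aux \'equations du
second ordre \`a points critiques fixes de P. Painlev\'e, Japan. J. Math.
{\bf 5} (1979).
\bibitem{PS} M. van der Put and M. F. Singer, {\it Galois Theory of Linear
Differential Equations}, Springer, 2003.
\bibitem{Sac} G. Sacc\`a, Compactifying Lagrangian fibrations, arXiv:2411.06505.
\bibitem{Sai} K. Saito, Quasihomogene isolierte Singularit\"aten von
Hyperfl\"achen, Invent. Math. {\bf 14} (1971).
\bibitem{STT} M.-H. Saito, T. Takebe and H. Terajima, Deformation of
Okamoto--Painlev\'e pairs and Painlev\'e equations, J. Algebraic Geom. {\bf 11}
(2002).
\bibitem{Sak} H. Sakai, Rational surfaces associated with affine root systems
and geometry of the Painlev\'e equations, Comm. Math. Phys. {\bf 220} (2001).
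\bibitem{SV} A. Shapere and C. Vafa, BPS structure of Argyres--Douglas
superconformal theories, arXiv:hep-th/9910182.
\bibitem{Sh} S. Shimomura, Critical behaviours of the fifth Painlev\'e
transcendents and the monodromy data, arXiv preprint, February 2016.
\bibitem{Si} C. Simpson, The Hodge filtration on nonabelian cohomology, Proc.
Sympos. Pure Math. {\bf 62}, Part 2 (1997).
\bibitem{St} J. Steenbrink, Intersection form for quasi-homogeneous
singularities, Compositio Math. {\bf 34} (1977).
\bibitem{Um} H. Umemura, Second proof of the irreducibility of the first
differential equation of Painlev\'e, Nagoya Math. J. {\bf 117} (1990).
\bibitem{XY} D. Xie and S.-T. Yau, 4d $\mathcal{N}=2$ SCFT and singularity
theory, Part I: Classification, arXiv:1510.01324.
\end{thebibliography}
\end{document}
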